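\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\R}{{\mathbf R}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\Ve}{V_{\rm eff}}
\newcommand{\wick}[1]{{:}#1{:}}

\begin{document}

\title{Adiabatic evolution and decay of a false vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We investigate the real-time dynamics of the metastable phase, or false vacuum, of a closed and arbitrarily large quantum ferromagnet: the $\phi^4$ field theory in two space-time dimensions, in an external field. Our main result is that the false vacuum decays. Uniformly in the volume, no state of bounded energy density stays close to it for longer than $\exp((B/2+o(1))/\hbar)$, where $B$ is the action of Coleman's bounce. This is the time scale predicted by the theory of bubble nucleation. The proof rests on an inequality, valid at every coupling strength, which says that a certain time-averaged effective potential becomes nonnegative. We derive it from causality and analyticity along light rays. We also prove an adiabatic theorem for the false vacuum on time scales $\exp(b/\hbar)$, with $b>0$ small. Together, these results show that exponentially slow sweeps of the field produce hysteresis, and they bound the field at which the metastable branch ends.
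\end{abstract}

\section{Introduction}

Metastable states of extended systems are common in nature. A ferromagnet in a slowly reversed magnetic field, for instance, keeps its magnetization for a while after the field has changed sign. It is believed to leave this state through the nucleation and growth of droplets of the stable phase \cite{La}. In a closed quantum system at zero temperature, the droplets must be created by tunnelling, and the metastable state is called a false vacuum. For a relativistic field, the calculations of \cite{VKO,Co,CC} give a nucleation rate $\Gamma\approx e^{-B/\hbar}$ per unit of space-time volume, where $B$ is the action of a Euclidean solution, the bounce. The droplets then expand at nearly the speed of light. In one space dimension, the converted fraction at time $t$ should thus be of order $\Gamma t^2$, and the lifetime should be $e^{B/2\hbar}$.

Abou Salem and Fr\"ohlich \cite{AF} proved adiabatic theorems for resonances on time scales short compared to the lifetime, and they named hysteresis in magnets as a goal of the theory. Later work on the adiabatic evolution of resonances (see \cite{EH,FMN,HMS}) deals with a single resonant state and does not reach extended systems. For the stochastic Ising model, the droplet picture is a theorem \cite{SS}. For closed quantum lattice systems, there are strong {\it lower} bounds on the lifetime of a false vacuum \cite{YL,YSL}, and there are numerical studies of its decay in field theory, such as \cite{ST}. We know of no proof that the false vacuum of an interacting, infinitely extended quantum field decays at all. The existence of a bounce does not settle this question. A tilted double well in quantum mechanics has a bounce but no decay, and it was recently pointed out in \cite{Du} that similar cancellations affect lattice field theories, the continuum case being left open.

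In this paper, we treat the $\phi^4_2$ model in a time-dependent external field. We begin with short time scales (Section 2). As in the analysis of shape resonances in \cite{AF}, instantaneous metastable states are defined by an auxiliary, confining Hamiltonian. We show that the true state follows them during sweeps of duration $e^{b/\hbar}$, for small $b>0$, in volumes larger than the distance that light travels during the sweep (Theorem 2.3). The tools are convexity \cite{BL} and the adiabatic expansion \cite{Ne}.

Our second result is an inequality for arbitrary states of bounded energy density, at arbitrary coupling (Theorem 3.3). Let $\Ve(y)$ be the space-time average of the expectation of $\wick{V(\phi+y)-V(\phi)-yV'(\phi)}$, where $V$ is the potential. We prove that $\Ve$ becomes nonnegative as the averaging time grows, with an explicit error that does not depend on the volume. No droplet has to be followed in time. Instead, we probe the state with a very thin droplet that moves along a light ray, and we continue a correlation function analytically in the width of the droplet. The strategy of extracting a sign from causality and analyticity near the light cone is that of Hartman, Kundu and Tajdini in their derivation of the averaged null energy condition \cite{HKT}; see also \cite{BW,LW}. In the vacuum, $\Ve$ is the effective light-front potential of \cite{Bu}. In a thermal state, its sign is the criterion of \cite{BM} for runaway bubble walls.

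The third and main result follows from this inequality: the false vacuum cannot survive beyond the time $\exp((B/2+o(1))/\hbar)$, however it is prepared (Theorem 4.1). We deduce that, in a sweep of duration $e^{b/\hbar}$, the metastable branch cannot be followed past a field at which $B<2b$ (Theorem 4.2). Two things are not proved here. Our lower bound on the lifetime is exponential in $1/\hbar$, but its exponent does not reach $B/2$. And we do not describe the state to which the system finally relaxes.

\section{Adiabatic evolution of the false vacuum}

This section introduces the model and its instantaneous metastable states. Its main result is Theorem 2.3.

\subsection{The model}

Space is a circle $S_L$ of length $L\ge 4$. For $k\in(2\pi/L){\mathbf Z}$, we set $\omega_k=\sqrt{1+k^2}$ and $\hat f(k)=\int e^{-ikx}f(x)dx$. The field $\phi$ and its momentum $\Pi$ satisfy $[\phi(x),\Pi(y)]=i\hbar\delta(x-y)$. They act on the Fock space of the annihilation operators
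\begin{equation}\label{ak}
a_k=(2\hbar L\omega_k)^{-1/2}\big(\omega_k\hat\phi(k)+i\hat\Pi(k)\big).
\end{equation}
Let $N=\sum a_k^*a_k$ and $H_0=\hbar\sum\omega_ka_k^*a_k$. Colons denote Wick ordering. The Hamiltonian in the external field $h\in[-1,1]$ is
\begin{equation}
H(h):=H_0+\int_{S_L}\wick{V_h(\phi)-\tfrac12\phi^2}\,dx,\qquad V_h(y):=\tfrac14(y^2-1)^2-hy .
\end{equation}
Rescaling the field shows that $\hbar$ plays the role of the coupling constant. We let it vary in an arbitrary, fixed interval $(0,\hbar_1]$. For $h<h_c:=2/\sqrt{27}$, the potential has a local minimum $y_h<-1/\sqrt3$. For $0<h<h_c$, this minimum is not the global one, and we call it the false vacuum.

We use the following standard facts; see \cite{GJ1,GJ2,Ro,DG}.\footnote{They are often stated for a spatial cutoff on the line. The proofs on the circle are the same, with sums in place of momentum integrals. We need no uniformity in $L$ or $\hbar$ in (F1)--(F3).}
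\begin{itemize}
\item[(F1)] $H(h)$ is bounded below, and is essentially selfadjoint on $C^\infty(H_0)$.
\item[(F2)] The propagation speed is one. That is, conjugation by $e^{itH(h)/\hbar}$ maps the von Neumann algebra generated by $\phi$ and $\Pi$ in an open interval $(x_1,x_2)$ into that of $(x_1-|t|,x_2+|t|)$.
\item[(F3)] $N^j(H(h)+i)^{-j}$ is bounded for every $j$. A Wick monomial of degree $n$ is bounded relative to $(N+1)^{n/2}$, by a constant times the $\ell^2$-norm of its kernel.
\end{itemize}
In particular, the domain of $H(h)$ does not depend on $h$. We consider solutions $\psi_t=U(t)\psi_0$ of
\begin{equation*}
i\hbar\partial_t\psi_t=H(h(t))\psi_t,\qquad 0\le t\le T,
\end{equation*}
under the following assumptions, in which $E$ is an arbitrary, fixed constant.
\begin{itemize}
\item[(A1)] The function $h:[0,T]\to[-1,1]$ is $C^1$, with total variation at most $E$.
\item[(A2)] $\psi_0$ is a unit vector in the form domain, and $\langle\psi_0,H(h(0))\psi_0\rangle\le EL$.
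\end{itemize}
Constants $C$ may depend on $E$, but not on $\hbar$, $L$, $T$ or the solution. The symbol $o(1)$ refers to $\hbar\to0$, with the same uniformity. We define
\begin{equation}
m_j(t):=\frac1L\Big\langle\psi_t,\int\wick{\phi^j}\,dx\,\psi_t\Big\rangle,\qquad
\sigma(t,y):=m_2(t)-2ym_1(t)+y^2 .
\end{equation}
Thus $m_1$ is the magnetization, and $\sigma(t,y)$ is the mean square deviation of the field from the value $y$. We write $\phi_\ell(x)$ for the average of $\phi$ over $[x,x+\ell]$.

\bigskip
\noindent{\bf Lemma 2.1 (Energy bounds)}

{\it For $j\le3$ and $\epsilon>0$,
\begin{equation}\label{form}
H_0\le 2H(h)+CL,\qquad \pm\int\wick{\phi^j}\,dx\le\epsilon H(h)+C_\epsilon L .
\end{equation}
If (A1) and (A2) hold, then the expectations of $H(h(t))$ and $H_0$ in $\psi_t$ are at most $CL$, and
\begin{equation}\label{moments}
|m_j(t)|\le C\quad(j\le 3),\qquad m_2(t)\ge m_1(t)^2-o(1).
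\end{equation}}

{\it Proof.} The inequalities (\ref{form}) are cases of Lemma A.1(i) in the Appendix. The energy changes at the rate $-L\dot h\,m_1$, so (\ref{form}) and Gronwall's inequality bound the energies and the $m_j$. Lemma A.1(ii), applied to $Q=V_h+C+\epsilon^{-1}(\,\cdot-y)^2\ge0$ and $v=0$, gives $\sigma(t,y)\ge-\epsilon(C+o(1))$ for bounded $y$ and each fixed $\epsilon$. Now take $y=m_1(t)$. $\Box$

\subsection{Instantaneous metastable states}

Fix $h_1\in(0,h_c)$, and choose $a$ with $1/\sqrt3<a<|y_{h_1}|$. Then $a<1$, and $y_h\le y_{h_1}<-a$ for $h\le h_1$. We confine the field to the left well by means of
$$v(y):=\tfrac32\max(y+a,0)^2.$$
Let $\phi^\Lambda$ be the part of $\phi$ with $|k|\le\Lambda:=e^{\beta/\hbar}$. The auxiliary Hamiltonian is
\begin{equation}\label{H1}
H_1(h):=H_0+\int\Big(\wick{V_h(\phi^\Lambda)-\tfrac12(\phi^\Lambda)^2}+v(\phi^\Lambda_\ell)\Big)dx .
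\end{equation}
It is a Schr\"odinger operator in finitely many variables, plus the free energy of the remaining modes. Its positive, normalized ground state $\Omega_h$ is our {\it instantaneous} metastable state. Let $E_h$ be its energy, $\mu_h$ the distribution of $\phi$ in $\Omega_h$, and $\|\cdot\|_p$ the norm of $L^p(\mu_h)$. We set $M:=\int\phi\,dx$. Note that $H(h)-H_1(h)$ is a function of $\phi$.

\bigskip
\noindent{\bf Proposition 2.2}

{\it There are $\ell,\beta,c_0,c_1>0$ such that the following holds for small $\hbar$, uniformly in $L\ge4$ and $h\in[-1,h_1]$.
\begin{itemize}
\item[(i)] The spectral gap of $H_1(h)$ above $E_h$ is at least $c_0\hbar$.
\item[(ii)] In the state $\Omega_h$, the expectation of $H(h)/L$ is at most $V_h(y_h)+o(1)$, and that of $L^{-1}\int\wick{(\phi-y_h)^2}\,dx$ is $o(1)$.
\item[(iii)] $\|M-\mu_h(M)\|_p\le C_p\sqrt L$ for $p<\infty$, $\;\|\int\wick{\phi^2}\,dx\|_2\le CL$, and
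$$\|H(h)-H_1(h)\|_4\le Le^{-c_1/\hbar}.$$
\end{itemize}}

The proof is in the Appendix. Its main point is that the potential energy in (\ref{H1}) is uniformly convex.

\subsection{An adiabatic theorem}

We now let the field be $h(s)$, where $s=t/\tau$ is the rescaled time.

\bigskip
\noindent{\bf Theorem 2.3 (Adiabatic evolution of the false vacuum)}

{\it Let $h:[0,s_1]\to[-1,h_1]$ be $C^3$, let $0<b<b_0:=c_1/3$, and suppose that
$$\tau=e^{b/\hbar},\qquad 4\le L\le\tau^{5/4},\qquad\psi_0=\Omega_{h(0)}.$$
Then, for small $\hbar$ and a suitable real phase $\theta(s)$,
\begin{equation}\label{adiab}
\sup_{s\in[0,s_1]}\|\psi_{\tau s}-e^{i\theta(s)}\Omega_{h(s)}\|\le\tau^{-1/9}.
\end{equation}
Moreover, $\sigma(\tau s,y_{h(s)})=o(1)$ and $m_1(\tau s)=y_{h(s)}+o(1)$, uniformly in $s$.}

\bigskip
{\it Proof.} Let $P$ be the projection onto $\Omega=\Omega_h$, let $R=(H_1-E_h)^{-1}(1-P)$, and let $\overline M=M-\mu_h(M)$. Since $\partial_hH_1=-M$, perturbation theory gives
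\begin{equation*}
\partial_h\Omega=R\overline M\Omega,\quad
\partial_h\overline M=-2\langle\Omega,\overline MR\overline M\Omega\rangle,\quad
\partial_hR=R\overline MR-R^2\overline MP-P\overline MR^2 .
\end{equation*}
Consider a word in $R$ and $\overline M$ applied to $\Omega$, multiplied by expectations of such words in $\Omega$. Call it a term of order $n$ if $\overline M$ occurs $n$ times in all. By the formulas above, $\partial_h$ turns it into a sum of terms of order $n+1$.

Under $f\Omega\leftrightarrow f$, the semigroup $e^{-t(H_1-E_h)}$ is Markovian. Hence $e^{-t(H_1-E_h)}-P$ has norm at most $2$ on $L^\infty(\mu_h)$, and at most $e^{-c_0\hbar t}$ on $L^2(\mu_h)$. By interpolation, $R$ has norm at most $C_p/\hbar$ on $L^p(\mu_h)$, for $2\le p<\infty$. H\"older's inequality and Proposition 2.2(iii) now show that a term of order $n$ is of the form $f\Omega$, with $\|f\|_4\le\hbar^{-C}L^{n/2}$.

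Put $\epsilon=\hbar/\tau$. With primes denoting derivatives in $s$, define
\begin{equation*}
\Phi_1=iR\Omega',\quad\Phi_2=iR\Phi_1',\quad\lambda=\langle\Omega,(R\Omega')'\rangle\in\R,\quad\Phi=\Omega+\epsilon\Phi_1+\epsilon^2\Phi_2 .
\end{equation*}
Then
\begin{equation*}
\big(i\epsilon\partial_s+E_h+\epsilon^2\lambda-H_1\big)\Phi=\epsilon^3(i\Phi_2'+\lambda\Phi_1)+\epsilon^4\lambda\Phi_2 .
\end{equation*}
Here, and in $\Phi$, the coefficient of $\epsilon^n$ is a sum of terms of order at most $n$. Take $\theta(s)=-\int_0^s(\epsilon^{-1}E_h+\epsilon\lambda)$. Duhamel's formula for $e^{i\theta}\Phi$ and Proposition 2.2(iii) bound the left side of (\ref{adiab}) by
\begin{equation*}
\hbar^{-C}\big(L^{1/2}\tau^{-1}+L^{3/2}\tau^{-2}+L^2\tau^{-3}+\tau Le^{-c_1/\hbar}\big)\le4\hbar^{-C}\tau^{-1/8}.
\end{equation*}
This proves (\ref{adiab}).

Finally, write $\psi_{\tau s}=e^{i\theta}(\Omega+\xi)$ and $A=L^{-1}\int\wick{(\phi-y_h)^2}\,dx$. By Proposition 2.2, $\langle\Omega,A\Omega\rangle=o(1)$ and $|\langle\xi,A\Omega\rangle|\le C\|\xi\|$. By Lemma 2.1, $|\langle\xi,A\xi\rangle|\le C\delta+C_\delta\|\xi\|^2$ for every $\delta>0$. So $\sigma=o(1)$, and the claim on $m_1$ follows from (\ref{moments}). $\Box$

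\section{Positivity of the effective potential}

From now on, the solution $\psi_t$ is arbitrary, and $\hbar$ need not be small. Besides (A1) and (A2), we assume that light rays leaving a point in opposite directions do not meet again before time $T$.
\begin{itemize}
\item[(A3)] $L\ge2T+4$.
\end{itemize}
No upper bound on $L$ is imposed. Let $\rho_t$ be the state $\langle\psi_t,\cdot\,\psi_t\rangle$ averaged over the translations of $S_L$. Since translations commute with the dynamics, $\rho_t=\rho_0(U(t)^*\cdot U(t))$. A bar over $m_j$ denotes the average over $t\in[0,T]$. The effective potential is
\begin{align}
\Ve(y)&:=\frac1T\int_0^T\rho_t\big(\wick{V_{h(t)}(\phi+y)-V_{h(t)}(\phi)-yV_{h(t)}'(\phi)}\big)dt\nonumber\\
&\phantom{:}=\tfrac12(3\overline m_2-1)y^2+\overline m_1y^3+\tfrac14y^4 .\label{Veff}
\end{align}

The main result of this section is Theorem 3.3. To prove it, we compare a right-moving pulse of width $\zeta$, created at time $0$, with the same pulse created at time $T$ on the same light ray. To first order in $\zeta$, the two differ by a phase proportional to $\zeta T\Ve$. Causality lets us continue their overlap to complex $\zeta$, where the phase becomes a change of modulus. The Cauchy--Schwarz inequality then limits how negative $\Ve$ can be.

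\subsection{The right-moving current at short distances}

By a {\it test function} we mean a real, smooth, compactly supported function with integral zero. Let $J=\Pi-\partial_x\phi$ and $W(f)=e^{-iJ(f)/\hbar}$. Then
\begin{gather}
W(f)^*\phi W(f)=\phi+f,\qquad W(f)^*\Pi W(f)=\Pi-f',\label{shift}\\
W(f)W(g)=e^{-\frac i\hbar\int f'g}\,W(f+g).\label{weyl}
\end{gather}
We denote translates by $f^x=f(\cdot-x)$, and dilates by $f_\eta=f(e^{-\eta}\,\cdot)$. For test functions on the line, put
\begin{equation*}
(f,g):=\frac1\pi\int_0^\infty k\,\overline{\hat f(k)}\,\hat g(k)\,dk .
\end{equation*}
This scalar product is dilation invariant, and ${\rm Im}(f,g)=\int f'g$. In the Fock space over $L^2(\R_+,k\,dk/\pi)$, let $|f\rangle$ be the normalized coherent vector of $\hat f/\sqrt\hbar$, so that
\begin{equation}\label{coh}
\langle f|g\rangle=\exp\Big(\frac1\hbar\big[(f,g)-\tfrac12(f,f)-\tfrac12(g,g)\big]\Big).
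\end{equation}
This is the expectation of $W(f)^*W(g)$ in the vacuum of the massless current. The next lemma says that every state of bounded energy density looks like this vacuum at short distances. It is essential that the error is {\it quadratic} in the length scale.

\bigskip
\noindent{\bf Lemma 3.1 (Short-distance behaviour)}

{\it Suppose that (A1) and (A2) hold, and let $f,g$ be test functions supported in $[-1,1]$. Then, for all $\eta,\eta'\le0$ and $t\in[0,T]$,
\begin{equation}\label{UV}
\big|\rho_t\big(W(g_\eta)^*W(f_{\eta'})\big)-\langle g_\eta|f_{\eta'}\rangle\big|\le C\hbar^{-2}\big(e^{2\eta}+e^{2\eta'}\big),
\end{equation}
where $C$ depends on $f$ and $g$.}

\bigskip
{\it Proof.} Write $\rho=\rho_t$. For $k>0$, (\ref{ak}) gives
\begin{equation*}
i\hat J(k)=\Big(\frac{\hbar L}{2\omega_k}\Big)^{1/2}\big[(\omega_k+k)a_k-(\omega_k-k)a_{-k}^*\big],\qquad[\hat J(k),\hat J(k)^*]=2\hbar Lk .
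\end{equation*}
Since $\omega_k-k\le\omega_k^{-1}$, we have $\sum_{k>0}\hat J(k)^*\hat J(k)\le4LH_0+\hbar L^2$. By Lemma 2.1, the numbers $n_k:=L^{-2}\rho(\hat J(k)^*\hat J(k))$ satisfy
\begin{equation}\label{nk}
\sum_{k>0}n_k\le C .
\end{equation}
For a test function $u$ on $S_L$, we have $J(u)=A+A^*$, where
\begin{equation*}
A=\frac1L\sum_{k>0}\overline{\hat u(k)}\hat J(k),\qquad[A,A^*]=\hbar q(u),\qquad q(u):=\frac2L\sum_{k>0}k|\hat u(k)|^2 .
\end{equation*}
For $j\in{\mathbf Z}$, let $A_j$ be the part of $A$ with $2^j\le k<2^{j+1}$. By translation invariance of $\rho$,
\begin{equation*}
\nu(u):=\sum_j\rho(A_j^*A_j)^{1/2}=\sum_j\Big(\sum_{2^j\le k<2^{j+1}}|\hat u(k)|^2n_k\Big)^{1/2}.
\end{equation*}
This is a translation invariant seminorm. Let $\rho_{\rm vac}(W(u)):=e^{-q(u)/2\hbar}$ be the Fock state of the current on $S_L$, and set
$$e(r):=\sup\big\{|(\rho-\rho_{\rm vac})(W(u))|:\ \nu(u)\le r\big\}\le2 .$$

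With $W=W(\lambda u)$, the commutation relations give
\begin{equation*}
\partial_\lambda\rho(W)=-\frac{\lambda q(u)}\hbar\rho(W)-\frac i\hbar\big[\rho(A^*W)+\rho(WA)\big].
\end{equation*}
Integrating this equation, we find
\begin{equation}\label{ode}
|(\rho-\rho_{\rm vac})(W(u))|\le\frac2\hbar\sup_{|\lambda|\le1}\sum_j|\rho(W(\lambda u)A_j)| .
\end{equation}
Choose a Schwartz function $\chi$ with $\hat\chi=1$ on $[1,2]$ and $\hat\chi=0$ on $(-\infty,0]$. Translation invariance of $\rho$ implies that
\begin{equation*}
\rho(W(\lambda u)A_j)=\rho(Z_j^*A_j),\qquad Z_j:=\int_\R2^j\,\overline{\chi(2^jx)}\,W(-\lambda u^x)\,dx .
\end{equation*}
In the representation of $\rho_{\rm vac}$, translations are given by $e^{-ixp}$ with $p\ge0$. As $\hat\chi(-2^{-j}p)=0$, the operator $Z_j$ annihilates the vacuum there. Using (\ref{weyl}) and $\nu(u^x-u^y)\le2\nu(u)$, we obtain
\begin{equation*}
\rho(Z_j^*Z_j)=(\rho-\rho_{\rm vac})(Z_j^*Z_j)\le\|\chi\|_{L^1}^2\,e(2\nu(u)).
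\end{equation*}
By (\ref{ode}) and the Cauchy--Schwarz inequality, $e(r)\le dr\,e(2r)^{1/2}$, with $d=2\|\chi\|_{L^1}/\hbar$. The function $G(r)=e(r)/(2dr)^2$ therefore satisfies $G(r)\le G(2r)^{1/2}$. It is at most $1$ for large $r$, and hence for all $r>0$. We have shown that
\begin{equation}\label{quad}
|\rho(W(u))-e^{-q(u)/2\hbar}|\le C\hbar^{-2}\nu(u)^2 .
\end{equation}

Now take $u=f_{\eta'}-g_\eta$. We have $\hat g_\eta(k)=e^\eta\hat g(e^\eta k)$ and $|\hat g(k)|\le C\min(|k|,|k|^{-1})$, and likewise for $f$. With (\ref{nk}), this gives $\nu(u)\le C(e^\eta+e^{\eta'})$. Away from the origin, the kernel of the multiplier $|k|$ is $-1/(\pi x^2)$. Poisson summation thus yields $|q(u)-(u,u)|\le C\|u\|_{L^1}^2\le C(e^{2\eta}+e^{2\eta'})$. The lemma follows from (\ref{weyl}), (\ref{coh}) and (\ref{quad}). $\Box$

\subsection{Transport along a light ray}

In this subsection, we replace the differentiability of $h$ by the following assumption, which will be removed later. Lemmas 2.1 and 3.1 are not affected.
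\begin{itemize}
\item[(R)] $h(t)$ is a step function, and $\psi_0$ belongs to $\D$, the domain of $H(h)^2$.
\end{itemize}
The space $\D$ does not depend on $h$. Indeed, $[H(h),M]=-i\hbar\int\Pi\,dx$, so $M$ maps $\D$ into the domain of $H(h)$, by (F1) and (F3). Consequently, $\psi_t$ remains bounded in $\D$, and $\|N^2\psi_t\|$ is bounded on $[0,T]$.

Define $W_t(f):=U(t)^*W(f^t)U(t)$. For a test function $f$ on the line, let $f^+$ and $f^-$ be its parts with positive and negative frequencies. Given test functions $f,g$ supported in $[-1,1]$, we set
\begin{gather*}
\Xi(\eta,\eta'):=\rho_0\big(W_T(g_\eta)^*W_0(f_{\eta'})\big),\qquad\eta,\eta'\le0,\\
\Theta_0(g,f):=\langle g|f\rangle,\qquad\Theta_1(g,f):=\langle g|f\rangle\int_\R\Ve(g^-+f^+)\,dx .
\end{gather*}
Note that $\Theta_j(g_s,f_s)=e^{js}\Theta_j(g,f)$.

\bigskip
\noindent{\bf Lemma 3.2 (Light-cone expansion)}

{\it Suppose that (R) holds. Then, for $\alpha,\alpha'\in\R$,
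\begin{equation}\label{LC}
\lim_{s\to-\infty}e^{-s}\big[\Xi(s+\alpha,s+\alpha')-\Theta_0(g_\alpha,f_{\alpha'})\big]=-\frac{iT}\hbar\,\Theta_1(g_\alpha,f_{\alpha'}).
\end{equation}
Whenever it is defined, the expression under the limit is bounded by $C'e^{|\alpha|+|\alpha'|}$.}

\bigskip
Here and in the proof, $C'$ may depend on $\hbar$, $L$, $T$ and the solution. It will not enter the final estimates.

\bigskip
{\it Proof.} For a test function $u$, let $\delta V(u):=\int\wick{V_h(\phi+u)-V_h(\phi)}\,dx$. This is a Wick polynomial of degree three. By (\ref{shift}) and (\ref{weyl}),
\begin{align*}
H(h)W(u)&=W(u)\Big(H(h)-J(u')+\int u'^2+\delta V(u)\Big),\\
\partial_tW(u^t)\big|_{t=0}&=\frac i\hbar W(u)\Big(J(u')-\int u'^2\Big).
\end{align*}
These identities hold on $C^\infty(H_0)$, and they extend to $\D$ by (F1) and (F3). Hence, on $\D$,
\begin{equation}\label{transport}
\partial_tW_t(u)=\frac i\hbar\,U(t)^*W(u^t)\,\delta V(u^t)\,U(t).
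\end{equation}

The covariance $\Sigma(x-y)$ of $\phi$ in the Fock vacuum has a logarithmic singularity. By Young's inequality, $\iint w(x)w(y)\Sigma(x-y)^n\le C'\|w\|_{L^{4/3}}^2$. Up to a constant, the left side is the squared norm of the kernels of $\int w\,\wick{\phi^n}\,dx$. So (F3) shows that $\delta V(g_\eta)$ maps every translate of $\psi_t$ to a vector of norm at most $C'e^{3\eta/4}$. The same holds for $f$. We integrate (\ref{transport}) for $g_\eta$, and then use (\ref{transport}) again to replace $W_0(f_{\eta'})$ by $W_t(f_{\eta'})$ under the integral. The result is
\begin{align}
\Xi(\eta,\eta')={}&\rho_0\big(W(g_\eta)^*W(f_{\eta'})\big)-\frac i\hbar\int_0^T\rho_t\big(\delta V(g_\eta)W(g_\eta)^*W(f_{\eta'})\big)dt\nonumber\\
&+O\big(C'e^{3(\eta+\eta')/4}\big).\label{duhamel}
\end{align}
The first term is controlled by Lemma 3.1. It remains to study the integrand.

Let $\phi_a(x)$ be the annihilation part of $\phi(x)$, and let $N'=\sum\omega_k^{1/9}a_k^*a_k$. H\"older's inequality gives $N'^3\le N^4+H_0/\hbar$. Since $\sum\omega_k^{-10/9}<\infty$, the vectors $\phi_a(x)^j\psi_t$, for $j\le3$, are well defined, bounded, and continuous in $x$. By (\ref{ak}) and (\ref{shift}),
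\begin{equation*}
\phi_a(x)W(u)=W(u)(\phi_a(x)+c_u(x)),\qquad c_u(x)=\frac1L\sum_k\frac{\omega_k+k}{2\omega_k}\hat u(k)e^{ikx}.
\end{equation*}
For $n\le3$ and any translate $\psi$ of $\psi_t$, we therefore have
\begin{equation}\label{normal}
\langle\psi,\wick{\phi(x)^n}W(u)\psi\rangle=\sum_{j=0}^n\binom nj\big\langle\phi_a(x)^j\psi,\,W(u)(\phi_a(x)+c_u(x))^{n-j}\psi\big\rangle .
\end{equation}
For $u=f_{\eta'}-g_\eta$, the function $c_u$ is bounded uniformly in $\eta,\eta'\le0$. So the integrand in (\ref{duhamel}) is at most $C'e^\eta$ in modulus. This proves the asserted bound.

Now fix $u=f_{\alpha'}-g_\alpha$, and let $s\to-\infty$. Convergence of Riemann sums gives $c_{u_s}(e^sx)\to u^+(x)$. The operator $W(u_s)$ displaces $a_k$ by $(2\hbar L\omega_k)^{-1/2}(\omega_k+k)\hat u_s(k)$. This sequence tends weakly to zero in $\ell^2$, while its squared norm tends to $(u,u)/\hbar$. Hence $W(u_s)$ converges weakly to the scalar $e^{-(u,u)/2\hbar}$. By (\ref{normal}) and (\ref{weyl}), $e^{-s}$ times the integrand in (\ref{duhamel}), at $\eta=s+\alpha$ and $\eta'=s+\alpha'$, converges to
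\begin{equation*}
\langle g_\alpha|f_{\alpha'}\rangle\int_\R\rho_t\Big(\wick{V_h\big(\phi(0)+u^+(x)+g_\alpha(x)\big)-V_h\big(\phi(0)+u^+(x)\big)}\Big)dx .
\end{equation*}
Because $\int g_\alpha=0$, the time average of the last integral is
$$\int_\R\big[\Ve(u^++g_\alpha)-\Ve(u^+)\big]dx.$$
Here $u^++g_\alpha=g_\alpha^-+f_{\alpha'}^+$. Moreover, $\int(u^+)^n=0$ for $n\ge2$, since $u^+$ has only positive frequencies. This proves (\ref{LC}). $\Box$

\subsection{A general inequality}

For a function $g$ on $(0,\infty)$, define the dilation invariant quantity
\begin{equation}\label{S}
S(g):=2\pi\int_0^\infty x\,g'(x)^2dx .
\end{equation}

\bigskip
\noindent{\bf Theorem 3.3 (Positivity of the effective potential)}

{\it Suppose that (A1)--(A3) hold, and let $g$ be a test function supported in $(0,1)$. Then, for every $\delta\in(0,1]$,
\begin{equation}\label{main}
\int\Ve(g(x))\,dx\ \ge\ -C\Big(\delta+\frac{\delta^2}\hbar\Big)-\frac CT\exp\Big(\frac{S(g)}{2\hbar}+\frac\pi\delta\Big).
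\end{equation}
The constant $C$ depends only on $g$, $E$ and $\hbar_1$.}

\bigskip
{\it Proof.} We may assume (R). Indeed, approximate $h$ uniformly by step functions of no larger variation, and approximate $\psi_0$ in the form norm by unit vectors in $\D$. By Duhamel's formula, the solutions converge in norm, and they remain bounded in the form norm. By (\ref{form}), $m_1(t)$ and $m_2(t)$ converge boundedly, so (\ref{main}) passes to the limit.

\medskip
{\it Step 1: Reflection.} Put $f(x):=-g(-x)$. The function $\hat g$ is entire, and it decays rapidly in the closed lower half-plane. Therefore $\hat g_\eta(k)=e^\eta\hat g(e^\eta k)$, for $k>0$, extends analytically to the strip $-\pi<{\rm Im}\,\eta<0$, and continuously to its closure. So do the vectors $|\pm g_\eta\rangle$, which remain bounded, and the functions $g_\eta^+\in L^2\cap L^4$, whose norms grow at most exponentially. On the lower edge of the strip,
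\begin{equation}\label{reflect}
|\pm g_{\eta-i\pi}\rangle=|\pm f_\eta\rangle,\qquad g^+_{\eta-i\pi}=f_\eta^+,\qquad\eta\in\R .
\end{equation}
This is the Bisognano--Wichmann relation \cite{BW} for coherent states.

For $\eta,\eta'\le0$, the function $f_{\eta'}$ is supported in $(-1,0)$, and the translate of $g_\eta$ by $T$ is supported in $(T,T+1)$. By (F2) and (A3),
\begin{equation}\label{causal}
[W_T(\pm g_\eta),W_0(f_{\eta'})]=0 .
\end{equation}

\medskip
{\it Step 2: An analytic function.} Let $\kappa:=S(g)/(2\pi\hbar)$. Let $p$ be the probability density on $\R$ proportional to $\eta^{-4}\sin^4(\eta/4\delta)\,e^{-\eta^2}$, and set
\begin{equation*}
\gamma(\eta):=e^{i\kappa\eta}p(\eta),\qquad\gamma^*(\eta):=e^{-i\kappa\eta}p(\eta).
\end{equation*}
These functions are entire. For real $\eta$ and $|y|\le\pi$,
\begin{equation}\label{p}
|p(\eta+iy)|\le C\delta^{-1}(1+|\eta|/\delta)^{-4}e^{|y|/\delta}e^{-\eta^2}.
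\end{equation}
It follows that
\begin{equation}\label{K}
K:=\sup_{|y|\le\pi}\int|\gamma(\eta+iy)|e^{2|\eta|}d\eta\le C\exp\Big(\frac{S(g)}{2\hbar}+\frac\pi\delta\Big).
\end{equation}
Define
\begin{equation*}
F(z):=\int_{-\infty}^0\int_{-\infty}^0\gamma^*(\eta-z)\,\gamma(\eta'-z-i\pi)\,\Xi(\eta,\eta')\,d\eta\,d\eta' .
\end{equation*}
Since $|\Xi|\le1$, the function $F$ is entire, and it is bounded on the strip $-\pi\le{\rm Im}\,z\le0$.

\medskip
{\it Step 3: Bounds on the edges of the strip.} For real $s$, consider the bounded operators
\begin{align*}
Y&=\int_{-\infty}^0\gamma(\eta-s)W_T(g_\eta)d\eta,&X&=\int_{-\infty}^0\gamma(\eta-s-i\pi)W_0(f_\eta)d\eta,\\
\widetilde Y&=\int_{-\infty}^0\gamma^*(\eta-s+i\pi)W_T(-g_\eta)d\eta,&\widetilde X&=\int_{-\infty}^0\gamma^*(\eta-s)W_0(-f_\eta)d\eta .
\end{align*}
We have $F(s)=\rho_0(Y^*X)$. By causality (\ref{causal}), we also have
$$F(s-i\pi)=\rho_0(\widetilde Y\widetilde X^*)=\rho_0(\widetilde X^*\widetilde Y).$$
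To each of the four operators we associate a vector, by replacing $W_t(u)$ with $|u\rangle$ and extending the integral to $\R$. By (\ref{reflect}) and a shift of contour, $X$ and $Y$ have the same vector, and so do $\widetilde X$ and $\widetilde Y$. The numbers $\langle-f_\eta|-f_{\eta'}\rangle$ and $\langle g_\eta|g_{\eta'}\rangle$ are complex conjugates, and they depend only on $\eta-\eta'$. So all four vectors have the norm
$$n_0:=\Big\|\int\gamma(\eta)|g_\eta\rangle d\eta\Big\|\le1 .$$

Each of the four operators involves a single time, so Lemma 3.1 applies to it. The tails $\eta>0$ are estimated by inserting $e^{2\eta}\ge1$. For $Z=X,Y,\widetilde X,\widetilde Y$, we obtain
\begin{equation*}
\rho_0(Z^*Z)\le n_0^2+D^2e^{2s},\qquad D:=CK/\hbar .
\end{equation*}
By the Cauchy--Schwarz inequality, $|F(z)|\le|n_0+\epsilon+iDe^z|^2$ on both edges of the strip, for every $\epsilon>0$. Inside the strip, ${\rm Re}(n_0+\epsilon+iDe^z)\ge\epsilon$. We apply the three-lines theorem to $F(z)/(n_0+\epsilon+iDe^z)^2$ and let $\epsilon\to0$. On the middle line, this gives
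\begin{equation}\label{upper}
|F(s-i\pi/2)|\le(n_0+De^s)^2 .
\end{equation}

\medskip
{\it Step 4: The limit $s\to-\infty$.} For $j=0,1$, let
\begin{equation*}
F_j(z):=\int_\R\int_\R\gamma^*(\alpha-z)\,\gamma(\alpha'-z-i\pi)\,\Theta_j(g_\alpha,f_{\alpha'})\,d\alpha\,d\alpha' .
\end{equation*}
These functions are entire. By scaling, $F_j(z)=e^{jz}F_j(0)$ for real $z$, and hence for all $z$. Another shift of contour, using (\ref{reflect}), yields
\begin{equation}\label{Fj}
F_j(0)=\iint\overline{\gamma(\alpha)}\gamma(\alpha')\,\Theta_j(g_\alpha,g_{\alpha'})\,d\alpha\,d\alpha' .
\end{equation}
In particular, $F_0(0)=n_0^2$. By Lemma 3.2, dominated convergence, and the Gaussian decay in (\ref{p}),
\begin{align*}
F(s-i\pi/2)&=F_0(-i\pi/2)-\frac{iT}\hbar e^sF_1(-i\pi/2)+o(e^s)\\
&=n_0^2-\frac T\hbar e^sF_1(0)+o(e^s),
\end{align*}
as $s\to-\infty$ with all other parameters fixed. Comparing the terms of order $e^s$ with those in (\ref{upper}), we conclude that
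\begin{equation}\label{sumrule}
{\rm Re}\,F_1(0)\ge-\frac{2\hbar Dn_0}T\ge-\frac{CK}T .
\end{equation}

\medskip
{\it Step 5: Evaluation of $F_1(0)$.} With $r=\alpha'-\alpha$, formula (\ref{Fj}) reads
\begin{equation*}
F_1(0)=\iint p(\alpha)p(\alpha')\,e^\alpha\,e^{i\kappa r}\langle g|g_r\rangle\int\Ve(g^-+g_r^+)\,dx\,d\alpha\,d\alpha' .
\end{equation*}
The function $r\mapsto(g,g_r)$ has a bounded second derivative, and its derivative at $0$ is $-i\int xg'^2=-i\hbar\kappa$. Since $|\langle g|g_r\rangle|\le1$, (\ref{coh}) gives $|e^{i\kappa r}\langle g|g_r\rangle-1|\le Cr^2/\hbar$. The coefficients of $\Ve$ are bounded, by (\ref{moments}), so the $x$-integral differs from $\int\Ve(g)$ by at most $C|r|e^{C|r|}$. Using (\ref{p}) with $y=0$, we find
\begin{equation*}
\Big|F_1(0)-\int\Ve(g)\,dx\Big|\le C\Big(\delta+\frac{\delta^2}\hbar\Big).
\end{equation*}
Together with (\ref{sumrule}) and (\ref{K}), this proves (\ref{main}). $\Box$

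\bigskip
\noindent{\bf Corollary 3.4 (Long-time averages at arbitrary coupling)}

{\it For all $\hbar,E,\epsilon>0$, there is a time $T_0$ such that (A1)--(A3) and $T\ge T_0$ imply
\begin{equation}\label{ineq}
3\overline m_2-2\overline m_1^{\,2}\ge1-\epsilon .
\end{equation}}

{\it Proof.} Otherwise, by (\ref{moments}), there is a sequence of solutions with $T\to\infty$ along which $(\overline m_1,\overline m_2)$ converges to a point with $3\overline m_2-2\overline m_1^{\,2}<1$. The limit $V_\infty$ of the polynomials (\ref{Veff}) is then negative at some point $y$. Letting $T\to\infty$ and then $\delta\to0$ in (\ref{main}), we get $\int V_\infty(g)\ge0$ for all test functions $g$ supported in $(0,1)$. By approximation, this extends to the step function that equals $y$ on an interval of length $d$, equals $-2yd$ on an interval of length $1/2$, and vanishes elsewhere. For this function, $\int V_\infty(g)=dV_\infty(y)+O(d^2)$, which is negative for small $d$. $\Box$

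\bigskip
\noindent{\it Remarks.}
\begin{itemize}
\item[(1)] A field concentrated at $y$ has $3m_2-2m_1^2=y^2$. The global minima of $V_h$ satisfy $|y|\ge1$, while every false vacuum has $|y_h|<1$. So the constant $1$ in (\ref{ineq}) separates the stable from the metastable branch exactly.

\item[(2)] The corollary applies to all eigenvectors of $H(h)$ with energy at most $EL$, once $L$ is large. None of them can therefore be concentrated at the false vacuum, in contrast to the tilted double well in quantum mechanics.
\end{itemize}

\section{Decay of the false vacuum and hysteresis}

We now apply Theorem 3.3 in the semiclassical regime. For $0<h<h_c$, let $\widetilde V_h(y):=V_h(y_h+y)-V_h(y_h)$, and define
\begin{equation}\label{B}
B(h):=\inf\Big\{\frac12\int_{\R^2}|\nabla u|^2:\ u\in C_0^\infty(\R^2)\text{ radial},\ \int_{\R^2}\widetilde V_h(u)<0\Big\}.
\end{equation}
This is the action of Coleman's bounce.\footnote{The bounce is a nonzero solution of $\Delta u=\widetilde V_h'(u)$ in $H^1(\R^2)$ of least action. By \cite{BGK} (see also \cite{BrL}), it can be taken radial, and its action is the minimum of $\frac12\int|\nabla u|^2$ over all $u\ne0$ with $\int\widetilde V_h(u)=0$. This minimum equals (\ref{B}). A small perturbation of the bounce makes $\int\widetilde V_h$ negative. Conversely, if $\int\widetilde V_h(u)<0$, then $\int\widetilde V_h(\lambda u)=0$ for some $\lambda\in(0,1)$.} Let $y_h^e$ be the exit point of the barrier, that is, the smallest $y>y_h$ with $V_h(y)=V_h(y_h)$.

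\bigskip
\noindent{\bf Theorem 4.1 (Decay of the false vacuum)}

{\it Let $0<h_*<h_c$ and $b>B(h_*)/2$. There is a constant $c>0$ with the following property. Suppose that (A1)--(A3) hold, that $T\ge e^{b/\hbar}$, and that $\hbar$ is small, depending on $h_*$, $b$ and $E$. Then
\begin{equation}\label{decay}
\frac1T\int_0^T\sigma(t,y_{h_*})\,dt\ge c .
\end{equation}
Suppose, in addition, that $h(t)\equiv h_*$, and that the energy density is at most $V_{h_*}(y_{h_*})+o(1)$. Then, for every $y_0<y^e_{h_*}$, there are $\ell,c'>0$ such that, for small $\hbar$,
\begin{equation}\label{fraction}
\frac1{TL}\int_0^T\int_{S_L}{\rm Prob}_{\psi_t}\big(\phi_\ell(x)>y_0\big)\,dx\,dt\ge c' .
\end{equation}}

Thus, by the time $e^{b/\hbar}$, the field has crossed the barrier in a fraction of space-time that is bounded below independently of $\hbar$ and of the volume.

\bigskip
{\it Proof.} Write $y_*=y_{h_*}$ and $\widetilde V=\widetilde V_{h_*}$. We first construct a test function $g$, supported in $(0,1)$, with
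\begin{equation}\label{g}
S(g)<2b,\qquad\int\widetilde V(g)\,dx<0 .
\end{equation}
Take an admissible function $u=u(r)$ in (\ref{B}) with $\frac12\int|\nabla u|^2<2b$, and put $g(x)=u(\sqrt x)$ for $x>0$. A change of variables gives
\begin{equation*}
S(g)=\frac12\int_{\R^2}|\nabla u|^2,\qquad\int_0^\infty\widetilde V(g)\,dx=\frac1\pi\int_{\R^2}\widetilde V(u),
\end{equation*}
so (\ref{g}) holds. Multiply $g$ by a cutoff $\chi$ that vanishes on $(0,\epsilon^2)$, equals $1$ on $(\epsilon,\infty)$, and satisfies $|x\chi'|\le C/|\log\epsilon|$. This preserves (\ref{g}) for small $\epsilon$. Next, make the integral of $g$ vanish by subtracting a multiple of $R^{-1}w(x/R)$, where $w\in C_0^\infty((1,2))$ has integral $1$. This changes both quantities in (\ref{g}) by $O(1/R)$. A dilation finally moves the support into $(0,1)$, and it preserves (\ref{g}).

The polynomial (\ref{Veff}) equals $\widetilde V$ when $(\overline m_1,\overline m_2)=(y_*,y_*^2)$. Hence $\int\Ve(g)$ is bounded above by a negative constant when $(\overline m_1,\overline m_2)$ lies in some neighborhood of this point. On the other hand, Theorem 3.3 with $\delta=\hbar^{3/4}$ gives
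\begin{equation*}
\int\Ve(g)\,dx\ge-C\hbar^{1/2}-C\exp\Big(\frac{S(g)-2b}{2\hbar}+\frac\pi{\hbar^{3/4}}\Big)=-o(1).
\end{equation*}
So $(\overline m_1,\overline m_2)$ lies outside that neighborhood for small $\hbar$. The left side of (\ref{decay}) equals $(\overline m_1-y_*)^2+(\overline m_2-\overline m_1^{\,2})$. The second term is at least $-o(1)$, by (\ref{moments}) and Jensen's inequality. This proves (\ref{decay}).

For (\ref{fraction}), choose $c_2>0$ and a bounded Lipschitz function $v\ge0$, vanishing on $(-\infty,y_0]$, such that
$$V_{h_*}(y)-V_{h_*}(y_*)+v(y)\ge c_2(y-y_*)^2\qquad\text{for all }y.$$
For $Z\in H^1(S_L)$, we have $\int|v(Z_\ell)-v(Z)|\le C\ell\int|Z'|\le\frac12\int Z'^2+C\ell^2L$. Lemma A.1(ii) therefore gives
\begin{equation*}
H(h_*)-LV_{h_*}(y_*)+\int v(\phi_\ell)\,dx\ge c_2\int\wick{(\phi-y_*)^2}\,dx-(C\ell^2+o(1))L .
\end{equation*}
By (\ref{decay}) and conservation of energy, the space-time average of the expectation of $v(\phi_\ell)$ is at least $c_2c-C\ell^2-o(1)$. For small $\ell$, this implies (\ref{fraction}). $\Box$

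\bigskip
We finally return to a slowly reversed field. Let $h:[0,1]\to[-1,1]$ be increasing and $C^3$, with $h(0)<0$ and $h(1)\ge h_c$. The field at time $t$ is $h(t/\tau)$.

\bigskip
\noindent{\bf Theorem 4.2 (Hysteresis)}

{\it Let $b>0$, $\tau=e^{b/\hbar}$ and $L\ge2\tau+4$.
\begin{itemize}
\item[(i)] Let $0<h_1<h_c$, and let $b_0$ and $\Omega_h$ be as in Section 2. If $b<b_0$, $L\le\tau^{5/4}$ and $\psi_0=\Omega_{h(0)}$, then
$$m_1(\tau s)=y_{h(s)}+o(1),\qquad\sigma(\tau s,y_{h(s)})=o(1),$$
uniformly in all $s$ with $h(s)\le h_1$. In particular, the magnetization stays opposite to the field for $0<h\le h_1$.
\item[(ii)] Let $b$ be arbitrary, let $\psi_0$ be any state satisfying (A2), and let $s_*$ be such that $0<h(s_*)<h_c$ and $B(h(s_*))<2b$. Then there is $c>0$ such that, for every sufficiently short open interval $I\ni s_*$,
$$\liminf_{\hbar\to0}\frac1{|I|}\int_I\sigma(\tau s,y_{h(s)})\,ds\ge c .$$
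\end{itemize}}

{\it Proof.} Part (i) is Theorem 2.3. For (ii), choose $b'$ with $B(h(s_*))/2<b'<b$. The time interval $\tau I$ has length at least $e^{b'/\hbar}$ for small $\hbar$. By Lemma 2.1, (A1)--(A3) hold on it, with a larger $E$. We apply Theorem 4.1 there, with $h_*=h(s_*)$. It remains to note that $|\sigma(t,y_{h(s)})-\sigma(t,y_{h_*})|\le C|I|$ for $s\in I$, by (\ref{moments}). $\Box$

\bigskip
\noindent{\it Remarks.}
\begin{itemize}
\item[(1)] As $h\uparrow h_c$, we have $B(h)\to0$. To see this, take $u=(3y_h^2-1)u_0$ in (\ref{B}), where $\int(u_0^2/2-u_0^3/\sqrt3)<0$. So, for every $b>0$, the metastable branch ends strictly before the field $h_c$ at which the barrier disappears. As $h\downarrow0$, a droplet with radius of order $1/h$ gives $B(h)\le C/h$. Hence the branch ends at a field no larger than $C/b=C/(\hbar\log\tau)$.

\item[(2)] Fix a constant field $h\in(0,h_c)$ and $E\ge1$. Define the lifetime $\tau_l(\epsilon)$ as the supremum of all $T$ for which some solution satisfying (A2) and (A3), on some circle, has $\sigma(t,y_h)\le\epsilon$ on $[0,T]$. Theorems 2.3 and 4.1 give
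\begin{equation*}
0<b_0\le\lim_{\epsilon\to0}\liminf_{\hbar\to0}\hbar\log\tau_l(\epsilon)\le\lim_{\epsilon\to0}\limsup_{\hbar\to0}\hbar\log\tau_l(\epsilon)\le\frac{B(h)}2 .
\end{equation*}
The upper bound holds for all $L\ge2T+4$, while the lower bound is proved for $L\le T^{5/4}$. Nucleation theory predicts that both limits equal $B(h)/2$. The matching lower bound remains open.
\end{itemize}

\section{Appendix}

\noindent{\bf A semiclassical lower bound on the energy}

\medskip
Let $Q$ range over a compact set of polynomials of degree four with positive leading coefficients. Fix $\ell\in(0,1]$ and a function $v\ge0$ with $|v(y)-v(y')|\le C|y-y'|(1+|y|+|y'|)$. Put
$$H_Q:=H_0+\int\big(\wick{Q(\phi)-\tfrac12\phi^2}+v(\phi_\ell)\big)dx.$$
Part (i) of the following lemma is the linear lower bound of Glimm and Jaffe, with uniformity in $\hbar$. The proof uses the variational method of \cite{BG}.

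\bigskip
\noindent{\bf Lemma A.1}

{\it (i) $H_Q\ge-CL$.

(ii) If $\int(\frac12Z'^2+Q(Z)+v(Z_\ell))\,dx\ge0$ for all $Z\in H^1(S_L)$, then $H_Q\ge-o(1)L$.}

\bigskip
{\it Proof.} Let $Y$ be the Gaussian field on $\R\times S_L$ with covariance $(1-\Delta)^{-1}$. Let ${\cal A}$ be the interaction $H_Q-H_0$, integrated over the Euclidean times $[0,t]$, with $t\ge1$. By the Feynman--Kac formula, the bottom of the spectrum of $H_Q$ is the limit, as $t\to\infty$, of $t^{-1}$ times the left side of
\begin{equation}\label{BD}
-\hbar\log{\mathbf E}\,e^{-{\cal A}(\sqrt\hbar Y)/\hbar}\ge{\mathbf E}\inf_{Z\in H^1(\R\times S_L)}\Big({\cal A}(\sqrt\hbar Y+Z)+\frac12\|Z\|_{H^1}^2\Big).
\end{equation}
Inequality (\ref{BD}) follows from the Bou\'e--Dupuis formula \cite{BD,Us}. That formula expresses the left side as an infimum over random shifts $Z$, with a cost of at least $\frac12\|Z\|_{H^1}^2$. It applies because ${\cal A}$ and $e^{-{\cal A}/\hbar}$ have moments of all orders, by Nelson's estimate.

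Divide $[0,t]\times S_L$ into rectangles $\square$ with sides between $1$ and $2$, and set
\begin{equation*}
{\cal F}=\int_{[0,t]\times S_L}\big(\tfrac12|\nabla Z|^2+Q(Z)+v(Z_\ell)\big),\qquad{\cal E}_\square=1+\int_\square(|\nabla Z|^2+Z^4).
\end{equation*}
Then ${\cal F}\ge c\sum{\cal E}_\square-CtL$ for some $c>0$. The bracket in (\ref{BD}) is at least ${\cal F}$ plus two kinds of terms.

The first kind are bounded multiples of $\hbar^{j/2}\int_\square Z^i\,\wick{Y^j}$, with $j\ge1$ and $i+j\le4$. The function $Z^i1_\square$ has $L^1$-norm at most $C{\cal E}_\square^{3/4}$, and total variation at most $C{\cal E}_\square$. By interpolation, its norm in the Besov space $B^{1/2}_{1,1}$ is at most $C{\cal E}_\square^{7/8}$. The local norms $X_\square$ of the Wick powers $\wick{Y^j}$ in the dual space $B^{-1/2}_{\infty,\infty}$ have moments of all orders, uniformly in $L$. By Young's inequality, these terms are bounded by $\epsilon{\cal E}_\square+C_\epsilon\hbar^4X_\square^8$.

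The second kind is the integral of $v(Z_\ell+\sqrt\hbar Y_\ell)-v(Z_\ell)$. The integrand is bounded by $\epsilon(1+Z_\ell^4)+C_\epsilon\hbar Y_\ell^2$, and $Y_\ell$ has bounded variance.

Absorbing $\epsilon\sum{\cal E}_\square$ into ${\cal F}$, we find that the right side of (\ref{BD}) is at least
$$(1-C\epsilon)\inf{\cal F}-(C\epsilon+C_\epsilon\hbar)tL$$
for small $\epsilon$. We always have $\inf{\cal F}\ge-CtL$, which gives (i). Under the hypothesis of (ii), $\inf{\cal F}\ge0$. $\Box$

\bigskip
\noindent{\bf Proof of Proposition 2.2, Section 2}

\medskip
{\it Convexity.} The Wick constant $c_\Lambda=\frac\hbar{2L}\sum_{|k|\le\Lambda}\omega_k^{-1}$ is at most $\beta$ for small $\hbar$. Up to a constant, the potential energy of the modes $Z=\phi^\Lambda$ in (\ref{H1}) is
\begin{equation*}
{\cal U}(Z)=\int\Big(\tfrac12Z'^2+V_h(Z)-\tfrac32c_\Lambda Z^2+v(Z_\ell)\Big)dx .
\end{equation*}
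Its second variation in the direction $\xi$ is
$$\int\big(\xi'^2+(3Z^2-1-3c_\Lambda)\xi^2+v''(Z_\ell)\xi_\ell^2\big)dx.$$
Let $I_x=[x,x+\ell]$. If $Z_\ell(x)\le-a$, the average of $Z^2$ over $I_x$ is at least $a^2$. Otherwise, $v''(Z_\ell(x))=3\ge3a^2$. In both cases,
\begin{equation*}
3(Z^2\xi^2)_\ell(x)+v''(Z_\ell(x))\xi_\ell(x)^2\ge3a^2\min_{I_x}\xi^2\ge3a^2\Big((1-\ell)\xi(x)^2-\int_{I_x}\xi'^2\Big).
\end{equation*}
Integrating over $x$, we see that the second variation is at least
\begin{equation}\label{convex}
(1-3a^2\ell)\int\xi'^2+\big(3a^2(1-\ell)-1-3\beta\big)\int\xi^2\ \ge\ c_0^2\int(\xi'^2+\xi^2).
\end{equation}
The last inequality holds for small $\ell$, $\beta$ and $c_0\le1$, because $3a^2>1$. We fix these three constants.

By (\ref{convex}), ${\cal U}$ is the potential of oscillators with frequencies $c_0\omega_k$, plus a convex function. The distribution of $\phi^\Lambda$ under $\mu_h$ is therefore the Gaussian ground state distribution of these oscillators, multiplied by a log-concave function \cite{BL}.\footnote{This follows from the Trotter formula, since Mehler's semigroup preserves log-concavity by Pr\'ekopa's theorem.} Such a measure satisfies the Poincar\'e inequality of the Gaussian, and its centered linear functionals are sub-Gaussian, with at most the Gaussian variance \cite{BL}. Here the Poincar\'e inequality gives ${\rm Var}(F)\le\frac\hbar{2c_0}\mu_h(|\nabla F|^2)$, while the quadratic form of $H_1(h)-E_h$ at $F\Omega_h$ is $\frac{\hbar^2}2\mu_h(|\nabla F|^2)$. The remaining modes have gap at least $\hbar$. This proves (i).

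Moreover, $M$, $\phi^\Lambda(x)$ and $\phi^\Lambda_\ell(x)$ are sub-Gaussian about their means, with variance parameters at most
\begin{equation}\label{var}
\hbar L/(2c_0),\qquad c_\Lambda/c_0,\qquad\hbar/(2c_0\ell),
\end{equation}
respectively. The field $\phi^>=\phi-\phi^\Lambda$ is independent of $\phi^\Lambda$, and it has its free Gaussian distribution.

\medskip
{\it Proof of (ii).} The Fock vacuum shifted by $y_h$ is a trial state, which gives $E_h\le L(V_h(y_h)+o(1))$. Wick polynomials of $\phi$ and of $\phi^\Lambda$ have the same expectation in $\Omega_h$. The expectations of $v(\phi_\ell)$ and $v(\phi_\ell^\Lambda)$ differ by $O(\hbar)$, as $0\le v''\le3$. So the expectation of $H(h)+\int v(\phi_\ell)dx$ is at most $L(V_h(y_h)+o(1))$, and the first claim follows.

The estimate (\ref{convex}) also holds on $H^1(S_L)$, with $c_\Lambda$ replaced by $0$. In that case the constant $y_h$ is a critical point of ${\cal U}$, so ${\cal U}(Z)\ge LV_h(y_h)+\frac12c_0^2\int(Z-y_h)^2$. By Lemma A.1(ii),
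\begin{equation*}
H(h)+\int v(\phi_\ell)\,dx\ge LV_h(y_h)+\frac{c_0^2}2\int\wick{(\phi-y_h)^2}\,dx-o(1)L .
\end{equation*}
Together with (\ref{moments}), this proves the second claim. Since $\mu_h$ is translation invariant, it also shows that $\mu_h(\phi^\Lambda(x))=y_h+o(1)$.

\medskip
{\it Proof of (iii).} The bound on $M$ follows from (\ref{var}). So does the bound on $\int\wick{\phi^2}=\int\wick{(\phi^\Lambda)^2}+\int\wick{(\phi^>)^2}$, the last term having variance $O(L)$. The mean of $\phi_\ell^\Lambda(x)$ lies a fixed distance below $-a$. Hence (\ref{var}) gives $\|\int v(\phi^\Lambda_\ell)dx\|_4\le Le^{-c/\hbar}$ for some $c>0$.

With $Q(y)=y^4/4-y^2$, the rest of $H(h)-H_1(h)$ is
\begin{equation*}
\sum_{j=1}^4\frac1{j!}\int G_j(x)\,\wick{\phi^>(x)^j}\,dx,\qquad G_j=\wick{Q^{(j)}(\phi^\Lambda)} .
\end{equation*}
Let $\Sigma_>$ be the covariance of $\phi^>$. Convolution with $\Sigma_>^j$ has norm at most $C/\Lambda$ on $L^2(S_L)$. This is clear for $j=1$. For $j\ge2$, it follows from the Hausdorff--Young bound $\|\Sigma_>\|_{L^j}\le C\Lambda^{-1/j}$. Conditionally on $\phi^\Lambda$, Gaussian hypercontractivity therefore bounds the $L^4$-norm of the $j$-th term by $C\Lambda^{-1/2}\|G_j\|_{L^2(S_L)}$. By (\ref{var}), all moments of $G_j(x)$ are bounded. So the sum has norm at most $C(L/\Lambda)^{1/2}=C\sqrt L\,e^{-\beta/2\hbar}$ in $L^4(\mu_h)$. This proves (iii), for any positive $c_1<\min(c,\beta/2)$. $\Box$

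\end{document}
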